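\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hhalf}{H^{1/2}}
\newcommand{\Nc}{N_{\mathrm{c}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title[Collapse of White Dwarfs without Symmetry]{Collapse of White Dwarfs without Symmetry in Hartree- and Hartree-Fock Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove finite-time blow-up for the pseudo-relativistic Hartree- and Hartree-Fock equations without any symmetry assumption. If the particle number exceeds the Chandrasekhar number by at most a universal fraction, then every initial state of finite energy $\En$ and momentum $P$ with $\En+|P|<0$ collapses in finite time. This includes the boson star equation. For every particle number above the Chandrasekhar number, we also find an open set of collapsing data for the Hartree equations. Finally, we show that spherically symmetric states of negative energy collapse, in both theories, with no condition on smoothness, decay or angular momentum.
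\end{abstract}

\section{Introduction and Description of the Problem}

A white dwarf resists its own gravity through the degeneracy pressure of its electrons. Once the electrons are relativistic, their kinetic energy scales like the gravitational energy, and Chandrasekhar's theory \cite{Ch,LY} predicts collapse above a limiting mass. Fr\"ohlich and Lenzmann \cite{FL} proved a dynamical version of this prediction: smooth, compactly supported, spherically symmetric data of negative energy blow up in finite time under the Hartree flow. The later extensions to Hartree-Fock theory \cite{HS,HLLS} retain the symmetry. These results therefore leave open whether collapse survives a small deformation of the star. The purpose of this paper is to prove blow-up without symmetry.

\subsection{Heuristic Discussion}
Consider massless classical particles with Newtonian attraction, total energy $E$ and total momentum $P$. Their virial about a moving point, $a=\sum_k (x_k-X)\cdot p_k$, satisfies $\dot a=E-\dot X\cdot P$. Now replace $x-X$ by a vector field of size at most $R$. If the matter away from $X$ is too dilute to bind itself, and if $X$ moves slowly, then a suitable choice of this field gives
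\[
\dot a\le E-\dot X\cdot P-c\,|a|/R+O(1/R).
\]
When $E-\dot X\cdot P$ stays negative, $-a$ grows exponentially on the time scale $R$. If we let $R$ shrink to zero, then $a$ diverges in finite time.

For a spherical star one takes $X=0$. In general, the star could break into pieces, or its core could move quickly. Near the Chandrasekhar mass neither should happen, because a state of negative energy can spare little mass and little kinetic energy. The proofs below make this picture precise.

\subsection{The Evolution Equations}
Fix $m\ge0$ and $\kappa>0$, and put $\Omega=\sqrt{-\Delta+m^2}$. We regard a family $\Psi=(\psi_1,\dots,\psi_N)$ of functions on $\RR^3$ as a $\CC^N$-valued function, and we write
\[
\gamma(x,y)=\sum_k\psi_k(x)\overline{\psi}_k(y),\qquad \rho(x)=\rho_\Psi(x)=|\Psi(x)|^2 .
\]
The equations under study are
\begin{equation}\label{eq:evol}
i\partial_t\psi_k=\Omega\psi_k-\Big(\frac{\kappa}{|x|}*\rho\Big)\psi_k+\sigma\sum_{l=1}^N\psi_l\Big(\frac{\kappa}{|x|}*(\overline\psi_l\psi_k)\Big),\qquad \Psi(0)=\Phi .
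\end{equation}
For $\sigma=0$ these are the {\em Hartree equations} (H), and for $\sigma=1$ the {\em Hartree-Fock equations} (HF).

We use the following local theory; see \cite[Theorem 1 and Section 3.1]{FL}, and also \cite[Section 2]{HLLS}. For $\Phi\in\Hhalf$ there is a unique maximal solution $\Psi\in C([0,T);\Hhalf)\cap C^1([0,T);H^{-1/2})$. It depends continuously on $\Phi$ on compact time intervals. If $\Phi\in H^2$, then $\Psi\in C([0,T);H^2)\cap C^1([0,T);H^1)$ with the same $T$. If $T<\infty$, then $\|\Psi(t)\|_{\Hhalf}\to\infty$ as $t\to T$, and we say that the solution {\em blows up in finite time}.

\subsection{Conserved Quantities and the Chandrasekhar Number}
We set
\[
\Nn=\int\rho,\qquad K=\langle\Psi,\Omega\Psi\rangle,\qquad K_0=\langle\Psi,\sqrt{-\Delta}\,\Psi\rangle,\qquad P=\langle\Psi,-i\nabla\Psi\rangle,
\]
\[
D(f)=\frac12\iint\frac{f(x)f(y)}{|x-y|}\,\dd x\,\dd y,\qquad D=D(\Psi)=D(\rho).
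\]
The energy is
\[
\En=K-\frac\kappa2\iint\frac{\rho_2(x,y)}{|x-y|}\,\dd x\,\dd y,\qquad \rho_2(x,y)=\rho(x)\rho(y)-\sigma|\gamma(x,y)|^2 .
\]
Since $0\le\rho_2(x,y)\le\rho(x)\rho(y)$, we have $\En\ge K-\kappa D$. The flow conserves $\En$ and the Gram matrix $(\langle\psi_k,\psi_l\rangle)$ by \cite[Theorem 1]{FL}. It also conserves $P$; see the proof of Lemma \ref{lem:virial}.

We call a finite family in $\Hhalf$ {\em admissible} if its Gram matrix is at most the identity, that is, if $\gamma\le1$ as an operator. Applying one contraction of $L^2$ to all components preserves this property. For real $n>0$, let
\begin{equation}\label{eq:kn}
\kappa_n=\inf\big\{K_0(\Psi)/D(\Psi):\ \Psi\ne0\text{ admissible},\ \Nn(\Psi)\le n\big\},
\end{equation}
with any number of components allowed. By Lemma \ref{lem:binding} in Appendix B, $\kappa_n$ decreases continuously and strictly from $\infty$ to $0$. The {\em Chandrasekhar number} $\Nc$ is defined by $\kappa_{\Nc}=\kappa$; it is of order $\kappa^{-3/2}$ for small $\kappa$. Admissible data with $\Nn<\Nc$ give global solutions, by conservation of energy. Admissible data with $\En<0$ must have $\Nn>\Nc$.

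\subsection{Notation}
The letters $c$ and $C$ stand for positive universal constants, and $\lesssim$ means inequality up to such a constant. Further dependence is shown by a subscript. The ball of radius $r$ about $z$ is $B_r(z)$. We use the Kato, Hardy and Hardy-Littlewood-Sobolev inequalities \cite{He,LiLo} in the form
\begin{equation}\label{eq:classical}
\frac1{|x|}\le\frac\pi2\sqrt{-\Delta},\qquad \frac1{|x|^2}\le-4\Delta,\qquad D(f)\lesssim\Big(\int f\Big)^{2/3}\int f^{4/3}\quad(f\ge0).
\end{equation}
The constant $\pi/2$ is sharp. Recall also that $\sqrt{D(f)}$ is a Hilbert norm of $f$.

\section{Main Results}

\subsection{Blow-Up without Symmetry}

Our first result concerns all data whose particle number lies in a fixed relative window above $\Nc$.

\begin{theorem}[{\bf Collapse near the Chandrasekhar number}]\label{th:main}
There is a universal constant $c_*>0$ with the following property. Let $0<\eta\le1$, and let $\Phi=(\phi_1,\dots,\phi_N)\subset\Hhalf(\RR^3)$ be orthonormal in $L^2$, with
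\[
N\le(1+c_*\eta^{10})\,\Nc\qquad\text{and}\qquad \En(\Phi)+\eta|P(\Phi)|<0 .
\]
Then the solution of (H) or (HF) with data $\Phi$ blows up at a finite time $T$. Moreover, there is a point $x_*\in\RR^3$ such that
\[
\liminf_{t\to T-}\int_{B_r(x_*)}\rho_{\Psi(t)}\ge(1-\eta)N\qquad\text{for every }r>0 .
\]
\end{theorem}

\begin{remarks*}{\em
1) The constant $c_*$ does not depend on $N$, $\kappa$ or $m$. For data of zero momentum, such as real-valued data, negative energy suffices throughout the window $N\le(1+c_*)\Nc$. Real-valued data of negative energy exist for all the particle numbers listed in Theorem \ref{th:open}; see Step 1 of its proof.

2) For $N=1$, the function $u=\sqrt\kappa\,\psi_1$ solves the boson star equation
\[
i\partial_tu=\Omega u-(|x|^{-1}*|u|^2)u,
\]
whose critical mass is $\kappa_1$. Thus every $u_0\in\Hhalf$ with $\|u_0\|_{L^2}^2\le(1+c_*)\kappa_1$ and $K(u_0)-D(u_0)+|P(u_0)|<0$ blows up in finite time. Radial blow-up for this equation was proved in \cite{FLb}.

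3) The problem of relaxing spherical symmetry is raised in \cite[Remark 14]{LL10}. We know of no earlier criterion for finite-time blow-up without symmetry for any of these equations. Properties of nonradial solutions that are assumed to blow up are studied in \cite{LL11}. Theorem \ref{th:main} is comparable to the near-critical blow-up theorem of Merle and Rapha\"el \cite{MR} for NLS, and to Park's theorem \cite{Pa} for even solutions of the one-dimensional half-wave equation. Those works use modulation around a ground state and a spectral property, and they also bound the blow-up rate. We use neither tool and obtain no rate.

4) Equation (\ref{eq:evol}) has no Galilean or Lorentz invariance, so $P$ cannot be normalized to zero. We do not know whether the term $\eta|P|$ can be dropped. Nor do we decide whether all nonsymmetric data of large mass and negative energy blow up.
}\end{remarks*}

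The next theorem has no upper bound on the particle number.

\begin{theorem}[{\bf Stable collapse for every supercritical particle number}]\label{th:open}
Let $N>\Nc$ be an integer. In the set of orthonormal $N$-tuples, with the topology of $\Hhalf$, there is a nonempty open subset of data whose solutions of (H) blow up in finite time. The same holds for (HF) if $\kappa\le\kappa_*$ and $N\ge(1+C_*\kappa)\Nc$, where $\kappa_*,C_*>0$ are universal constants.
\end{theorem}

\begin{remark*}{\em
These data consist of a nearly critical core and an arbitrary dilute halo, which may carry most of the mass. For a white dwarf, $\kappa$ is of order $10^{-38}$.
}\end{remark*}

\subsection{Radial Blow-Up in the Energy Space}

Under spherical symmetry, the same method needs no restriction on the mass and no orthogonality.

\begin{theorem}[{\bf Radial collapse for all negative energies}]\label{th:radial}
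Let $\Phi\subset\Hhalf(\RR^3)$ satisfy $\En(\Phi)<0$, and suppose that the solution of (H) or (HF) has a radial density $\rho_{\Psi(t)}$ for all $0\le t<T$. Then $T<\infty$.
\end{theorem}

\begin{remarks*}{\em
1) The symmetry hypothesis holds if the initial density matrix satisfies $\gamma(Ox,Oy)=\gamma(x,y)$ for all $O\in SO(3)$, since the flow preserves this property \cite{FL,HLLS}. The proof of \cite[Theorem 3]{FL} also uses a radial density at all times.

2) That theorem treats (H) with data in $C_c^\infty$. The results for (HF) in \cite{HS,HLLS} require, besides extra smoothness and decay, a finite expectation of the squared angular momentum. Theorem \ref{th:radial} removes these conditions. The paper \cite{HLLS} also admits infinite rank and more general interactions, which we do not consider.
}\end{remarks*}

\section{Proof of Main Results}

Localized virial identities for fractional dispersion go back to \cite{BHL}. We use a multiplier whose error term has a good sign and controls the virial itself, as Nguyen and Dinh \cite{ND} do for radial fractional NLS with dispersion of order greater than one. At order one this gives only a linear differential inequality. We therefore shrink the radius in time, a device used by Liu \cite{Liu} for the radial Zakharov system. The step that removes the symmetry is the construction of a slowly moving center in Subsection \ref{sec:main}.

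We shall often use that, for smooth real $f$ with $f$ and its derivatives bounded,
\begin{equation}\label{eq:flux}
\frac{\dd}{\dd t}\int f\rho=\langle\Psi,i[\Omega,f]\Psi\rangle,\qquad\text{and that}\qquad \big\|[\Omega,e^{iq\cdot x}]\big\|\le|q| .
\end{equation}
The exchange term does not contribute to the first formula, because $\iint f(x)|\gamma(x,y)|^2/|x-y|$ is real. The second formula holds because the symbol of $\Omega$ is $1$-Lipschitz. By Fourier inversion, it implies
\begin{equation}\label{eq:comm}
\big\|[\Omega,f((\cdot-z)/\Lambda)]\big\|\le C_f/\Lambda\qquad\text{for }f\in C_c^\infty .
\end{equation}
Such commutator bounds control the transport of mass in \cite{LL11} as well.

\subsection{A Virial Inequality with Shrinking Radius}
Let $U(x,s)=(e^{-s\Omega}\Psi)(x)$ for $s>0$, and define the kinetic energy density
\begin{equation}\label{eq:e}
\ee(x)=\int_0^\infty\big(|\partial_sU|^2+|\nabla U|^2+m^2|U|^2\big)\,\dd s,\qquad \int\ee=K .
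\end{equation}
Here $\nabla$ acts on $x$ only. We write $\ee^0$ for the same density formed with $m=0$. For a real vector field $v$, let $A_v=-i(v\cdot\nabla+\frac12\dv v)$.

Given a center $X$ and a radius $R>0$, put $r=|x-X|$ and
\[
h(x)=\frac{r}{R+r},\qquad b(x)=\frac{R\,(x-X)}{R+r}.
\]
With $\hat r=(x-X)/r$, one finds $1-\nabla b=h+h(1-h)\,\hat r\otimes\hat r$ and $\partial_Rb=h^2\hat r$. Hence
\begin{equation}\label{eq:b1}
|b|=Rh,\qquad h\le1-\nabla b\le2h,\qquad |\partial_Rb|\le h,\qquad|\nabla h|\le1/R,
\end{equation}
the second relation in the sense of symmetric matrices. Moreover,
\begin{equation}\label{eq:b2}
|\nabla^2b|\lesssim\frac1{R+r},\qquad |\nabla^3b|+|\nabla^2\partial_Rb|\lesssim\frac1{Rr}.
\end{equation}
Let $a=\langle\Psi,A_b\Psi\rangle$. Lemma \ref{lem:kin}(ii) in Appendix A gives
\begin{equation}\label{eq:abound}
|a|\le R\int h\,\ee+C\Nn .
\end{equation}
Since $a$ does not involve $m$, the same bound holds with $\ee^0$ in place of $\ee$.

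Next, define
\[
w(x,y)=\frac1{|x-y|}-\frac{(x-y)\cdot(b(x)-b(y))}{|x-y|^3},\qquad W=\frac12\iint w(x,y)\rho(x)\rho(y).
\]
On a segment, $h$ takes its maximum at an endpoint. So (\ref{eq:b1}) yields
\[
0\le w(x,y)\le\frac{2\max\{h(x),h(y)\}}{|x-y|}\le\frac{2\min\{h(x),h(y)\}}{|x-y|}+\frac2R .
\]
Writing the minimum as $\int_0^1\one_{h(x)>\tau}\one_{h(y)>\tau}\,\dd\tau$, we obtain
\begin{equation}\label{eq:W}
W\le2\int_0^1D(\rho\one_{h>\tau})\,\dd\tau+\frac{\Nn^2}R .
\end{equation}

\begin{lemma}\label{lem:virial}
Let $\Psi(t)$ be an $\Hhalf$-solution of (H) or (HF), and let $X(t)$ and $R(t)>0$ be $1$-Lipschitz. Then $a(t)$ is continuous and, in the sense of distributions,
\[
\dot a\le\En-\dot X\cdot P-\big(1-|\dot R|-2|\dot X|\big)\int h\,\ee+\kappa W+\frac{C\Nn}R .
\]
\end{lemma}

\pf Suppose first that $\Phi\in H^2$. Then $a$ is locally Lipschitz. By (\ref{eq:evol}), at almost every time $\dot a$ is the sum of $\langle\Psi,A_{\partial_tb}\Psi\rangle$ and the derivative of $\En$ in the direction $iA_b\Psi$. The derivative of $\rho_2$ in this direction is $\dv_x(b(x)\rho_2)+\dv_y(b(y)\rho_2)$. Integration by parts gives
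\[
\dot a=\langle\Psi,A_{\partial_tb}\Psi\rangle+2\re\langle\Omega\Psi,iA_b\Psi\rangle-\frac\kappa2\iint\Big(\frac1{|x-y|}-w(x,y)\Big)\rho_2(x,y).
\]
The same computation with a constant field in place of $b$ shows that $P$ is conserved.

Since $w\ge0$ and $\rho_2(x,y)\le\rho(x)\rho(y)$, the last term is at most $\En-K+\kappa W$. By Lemma \ref{lem:kin}(iii), the middle term is at most $K-\int h\,\ee+C\Nn/R$. Finally,
\[
\partial_tb=-\dot X+v,\qquad v=\dot R\,\partial_Rb+(1-\nabla b)\dot X .
\]
By (\ref{eq:b1}) and (\ref{eq:b2}), we have $|v|\le(|\dot R|+2|\dot X|)h$ and $|\nabla^2v|\lesssim1/(Rr)$. Lemma \ref{lem:kin}(ii) now gives the inequality.

For general $\Phi$, approximate it by $H^2$ data and keep $X$ and $R$ fixed. All terms are continuous on $\Hhalf$, uniformly for $R$ in compact subsets of $(0,\infty)$. The claim follows by continuous dependence. \done

\begin{lemma}\label{lem:crit}
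Let $\varepsilon>0$ and $v_0\ge0$ satisfy $2v_0+2\varepsilon\le1$, and let $L\ge0$, $R_0>0$. Suppose that $T>R_0/\varepsilon$. Let $X(t)$ be $v_0$-Lipschitz on $[0,R_0/\varepsilon]$, and assume that on this interval
\begin{equation}\label{eq:hyp}
\kappa W\le(1-2v_0-2\varepsilon)\int h\,\ee+\frac LR\qquad\text{for all }0<R\le R_0 .
\end{equation}
Then
\begin{equation}\label{eq:concl}
-\big(\En+v_0|P|\big)\le\int\frac{|x-X(0)|}{R_0+|x-X(0)|}\,\ee^0_\Phi(x)\,\dd x+\frac{2L+C\Nn}{R_0}.
\end{equation}
\end{lemma}

\pf Take $R(t)=R_0-\varepsilon t$ and put $E=\En+v_0|P|$. Lemma \ref{lem:virial}, (\ref{eq:hyp}) and (\ref{eq:abound}) give
\[
\dot a\le E-\varepsilon\int h\,\ee+\frac{L+C\Nn}R\le E+\frac{\varepsilon a}R+\frac{L+C\Nn}R .
\]
Thus $\frac{\dd}{\dd t}(Ra)\le ER+L+C\Nn$. Since $T>R_0/\varepsilon$, the kinetic energy is bounded on $[0,R_0/\varepsilon]$. By (\ref{eq:abound}), $Ra\to0$ as $t\to R_0/\varepsilon$. Integration yields
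\[
-R_0\,a(0)\le\frac{ER_0^2}{2\varepsilon}+\frac{(L+C\Nn)R_0}\varepsilon .
\]
Now estimate $a(0)$ by (\ref{eq:abound}) with $\ee^0$, and use $2\varepsilon\le1$. \done

For fixed $X(0)$ and $L$, the right side of (\ref{eq:concl}) tends to zero as $R_0\to\infty$, by dominated convergence.

\subsection{Proof of Theorem \ref{th:main}}\label{sec:main}
By a {\em test wave} we mean a function $f(x)=|q|^{-1}\sin(q\cdot x+\vartheta)$ with $q\neq0$. It is $1$-Lipschitz, and $\|[\Omega,f]\|\le1$ by (\ref{eq:flux}).

The next lemma says that a nearly optimal family for (\ref{eq:kn}) is concentrated and carries little current. Part (b) adapts an argument of Banica \cite{Ba}, who bounds the current for NLS by varying the phase in a sharp inequality.

\begin{lemma}\label{lem:slow}
There is a universal $c_2\in(0,1]$ such that the following holds. Let $n>0$, $0<\mu\le1/20$ and $\delta=c_2\mu^5$. If $\Psi\ne0$ is admissible, $\Nn\le n$ and $K\le(1+\delta)\kappa_nD$, then:

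(a) some ball of radius $\ell=C_\mu n^2/D$ carries mass greater than $(1-\mu)n$;

(b) $|\langle\Psi,i[\Omega,f]\Psi\rangle|\le6\sqrt\mu\,n$ for every test wave $f$.
\end{lemma}

\pf By Lemma \ref{lem:binding}, $\kappa_{(1-\mu)n}\ge(1+c_1\mu)\kappa_n$ with a universal $c_1\in(0,1]$. Choose $\theta=c\mu^4$ so small that
\begin{equation}\label{eq:theta}
(1+c_1\mu)^{-1/4}+\theta^{1/4}<(1+c_1\mu/2)^{-1/4}.
\end{equation}
Then choose $c_2$ so that $\delta\le\min\{c_1\mu/2,\mu\theta\}$. Part (a) is Lemma \ref{lem:conc} with $\nu=(1+\delta)\kappa_n$, $n'=(1-\mu)n$ and $g=c_1\mu/3$.

For (b), split $\Psi=\Psi_<+\Psi_>$ by a sharp Fourier cutoff at the frequency $p_0=\theta K/n$. Both parts are admissible, and $K_0(\Psi_<)\le\theta K$. We claim that
\begin{equation}\label{eq:low}
\Nn(\Psi_<)\le\mu n .
\end{equation}
For $0<\alpha<1$ we have $\rho\le\alpha^{-1}\rho_{\Psi_>}+(1-\alpha)^{-1}\rho_{\Psi_<}$. Applying the norm $\sqrt D$ and optimizing in $\alpha$ gives $D^{1/4}\le D(\Psi_>)^{1/4}+D(\Psi_<)^{1/4}$. If (\ref{eq:low}) failed, then $\Nn(\Psi_>)\le(1-\mu)n$, and so
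\[
\Big(\frac K{(1+\delta)\kappa_n}\Big)^{1/4}\le D^{1/4}\le\Big(\frac K{(1+c_1\mu)\kappa_n}\Big)^{1/4}+\Big(\frac{\theta K}{\kappa_n}\Big)^{1/4}.
\]
This contradicts (\ref{eq:theta}).

Put $J=i[\Omega,f]$ and $G_\lambda=e^{-i\lambda f}\Omega e^{i\lambda f}-\Omega-\lambda J$ for $\lambda\in\RR$. Since $\frac{\dd}{\dd\lambda}e^{-i\lambda f}\Omega e^{i\lambda f}=e^{-i\lambda f}Je^{i\lambda f}$, we have $\|G_\lambda\|\le2|\lambda|$. Lemma \ref{lem:kin}(iv) and (\ref{eq:low}) therefore imply
\[
\langle\Psi,G_\lambda\Psi\rangle\le\langle\Psi_>,G_\lambda\Psi_>\rangle+4|\lambda|\sqrt\mu\,n\le\frac{\lambda^2n}{2p_0}+4|\lambda|\sqrt\mu\,n .
\]
On the other hand, $e^{i\lambda f}\Psi$ is admissible and has density $\rho$. Hence $K(e^{i\lambda f}\Psi)\ge\kappa_nD\ge K-\delta K$. It follows that
\[
-\lambda\langle\Psi,J\Psi\rangle\le\delta K+\frac{\lambda^2n}{2p_0}+4|\lambda|\sqrt\mu\,n .
\]
Taking $\lambda=\pm\sqrt\mu\,p_0$, we find $|\langle\Psi,J\Psi\rangle|\le\big(\frac{\delta}{\mu\theta}+\frac92\big)\sqrt\mu\,n\le6\sqrt\mu\,n$. \done

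The radius $\ell$ may tend to zero, and we need a center that follows the core to within a multiple of $\ell$. McShane's extension formula \cite{McS} provides one.

\begin{lemma}\label{lem:center}
Let $0<\mu\le1/20$. For $t$ in an interval, let $\varrho_t\ge0$ have total mass at most $n$, and mass greater than $(1-\mu)n$ in a ball $B_{\ell(t)}(Y(t))$. Suppose that
\begin{equation}\label{eq:transport}
\Big|\int f(\varrho_t-\varrho_{t'})\Big|\le6\sqrt\mu\,n\,|t-t'|+\mu n\|f\|_{L^\infty}
\end{equation}
for all $t,t'$ and all test waves $f$. Then there is a $21\sqrt\mu$-Lipschitz curve $X(t)$ with $B_{\ell(t)}(Y(t))\subset B_{5\ell(t)}(X(t))$ for all $t$.
\end{lemma}

\pf Suppose that $d=|Y(t)-Y(t')|>0$. Choose a test wave with $|q|=\pi/d$, $f(Y(t))=d/\pi$ and $f(Y(t'))=-d/\pi$. Then
\[
\int f\varrho_t\ge n\Big((1-2\mu)\frac d\pi-\ell(t)\Big),\qquad -\int f\varrho_{t'}\ge n\Big((1-2\mu)\frac d\pi-\ell(t')\Big).
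\]
Add these inequalities and use (\ref{eq:transport}). Since $(2-5\mu)/\pi>1/2$, we get
\begin{equation}\label{eq:pair}
|Y(t)-Y(t')|\le2\ell(t)+2\ell(t')+12\sqrt\mu\,|t-t'| .
\end{equation}
For $j=1,2,3$, define
\[
X_j(t)=\inf_{t'}\big\{Y_j(t')+2\ell(t')+12\sqrt\mu\,|t-t'|\big\}.
\]
The choice $t'=t$ shows that $X_j(t)\le Y_j(t)+2\ell(t)$, while (\ref{eq:pair}) shows that $X_j(t)\ge Y_j(t)-2\ell(t)$. Each $X_j$ is $12\sqrt\mu$-Lipschitz. It remains to note that $12\sqrt3<21$ and $2\sqrt3<4$. \done

The center is used through the following estimate. Let $\Psi$ be admissible, and let $0\le\varrho\le\rho$ have mass at most $\mu n$ outside $B_{5\ell}(X)$, where $\ell=C_\mu n^2/D(\varrho)$. Then, for every $R>0$,
\begin{equation}\label{eq:layer}
\int_0^1D(\varrho\one_{h>\tau})\,\dd\tau\le\frac{5C_\mu n^2}R+C(\mu n)^{2/3}\int h\,\ee .
\end{equation}
Indeed, for $\tau<5\ell/R$ we bound the integrand by $D(\varrho)$. For $\tau\ge5\ell/R$, the set $\{h>\tau\}$ lies outside $B_{5\ell}(X)$. In that case (\ref{eq:classical}) and Lemma \ref{lem:kin}(i) bound the integrand by $C(\mu n)^{2/3}\int_{h>\tau}\ee$.

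We now prove Theorem \ref{th:main}. Let $\mu=c\eta^2$, with a small universal $c$ to be fixed below. Let $\delta=c_2\mu^5$, and define $c_*$ by $\delta=c_*\eta^{10}$. Since $\En<0$, we have $N>\Nc$, and Lemma \ref{lem:binding}(a) gives
\[
\kappa=\kappa_{\Nc}\le\frac N{\Nc}\,\kappa_N\le(1+\delta)\kappa_N,\qquad\text{hence}\qquad\kappa N^{2/3}\lesssim1 .
\]
Also $K<\kappa D$ at all times. So Lemma \ref{lem:slow} applies to each $\Psi(t)$, with $n=N$. By (\ref{eq:flux}), the densities $\rho_{\Psi(t)}$ satisfy (\ref{eq:transport}). Lemma \ref{lem:center} yields a curve $X$ on $[0,T)$ with Lipschitz constant $v_0=21\sqrt\mu$. From (\ref{eq:W}) and (\ref{eq:layer}) we obtain
\[
\kappa W\le C\mu^{2/3}\int h\,\ee+\frac LR,\qquad L=(10C_\mu+1)\kappa N^2 .
\]
Fix $c$ so that $v_0\le\eta/8$ and $C\mu^{2/3}\le1/2$. Then (\ref{eq:hyp}) holds with $\varepsilon=1/8$. If $T$ were infinite, we could let $R_0\to\infty$ in (\ref{eq:concl}) and find $\En+v_0|P|\ge0$, contrary to the hypothesis. Thus $T<\infty$.

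As $t\to T$, the Lipschitz curve $X(t)$ converges to a point $x_*$. Moreover $D>K/\kappa\to\infty$, so $\ell(t)\to0$. Since $\mu\le\eta$, the concentration statement follows. \done

\subsection{Proof of Theorem \ref{th:open}}

\noindent{\em Step 1: The core.} Let $C$ be the constant in (\ref{eq:layer}). Choose $\mu>0$ with
\[
21\sqrt\mu\le\tfrac18,\qquad 4C\kappa(2\mu\Nc)^{2/3}\le\tfrac14 .
\]
If $\kappa\le\kappa_1$, then $\Nc\ge1$ and $\kappa\Nc^{2/3}\lesssim1$, and we take $\mu$ universal. Put $\delta=c_2\mu^5$ and $n=(1+\delta/3)\Nc$. Then $\kappa\le(1+\delta/3)\kappa_n$ by Lemma \ref{lem:binding}(a).

We select $n_0$ with
\[
n_0<n,\qquad n_0\le N,\qquad (1+\sigma\kappa)\kappa_{n_0}<\kappa .
\]
For (H), any $n_0$ slightly larger than $\Nc$ will do. For (HF), take $n_0=(1+C_*\kappa)\Nc$ with $C_*=4/c_1$, and let $\kappa_*\le\kappa_1$ be so small that $C_*\kappa_*<\delta/3$. Then Lemma \ref{lem:binding}(b) gives $\kappa\ge(1+2\kappa)\kappa_{n_0}$.

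By Lemma \ref{lem:binding}(c), there is a real-valued admissible $\Phi\subset C_c^\infty$ with $\Nn(\Phi)\le n_0$ and $(1+\sigma\kappa)K_0<\kappa D$. After adding zero components, it has exactly $N$ components. Kato's inequality and $\gamma^2\le\gamma$ give
\[
\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\le\frac\pi4\operatorname{tr}\big(\sqrt{-\Delta}\,\gamma^2\big)\le K_0 .
\]
So the energy $\En^0(\Phi)$ formed with $m=0$ is negative. After a unitary dilation, $\En^0(\Phi)+mN\le-2$. Note that $P(\Phi)=0$.

For $\epsilon>0$, let $\mathcal O_\epsilon$ be the set of orthonormal $N$-tuples $\Phi'$ with $K_0(\Phi'-\Phi)<\epsilon$. This set is open. To see that it is nonempty, let $G$ be the Gram matrix of $\Phi$. Choose a real smooth family $\Xi$, supported in $\{1<|x|<2\}$, with Gram matrix $1-G$. Adding a sufficiently spread-out unitary dilate of $\Xi$ to $\Phi$ gives a real-valued element of $\mathcal O_\epsilon$.

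Let $\Phi_j=\Phi+\Xi_j$ be any orthonormal $N$-tuples with $K_0(\Xi_j)\to0$. Then $\Xi_j$ is bounded in $L^2$ and tends to zero in $L^3$, hence in $L^{12/5}$. Both interaction terms are continuous on $L^{12/5}$, by the Hardy-Littlewood-Sobolev inequality. Since $\En\le\En^0+mN$, we get
\begin{equation}\label{eq:neg}
\En(\Phi_j)+|P(\Phi_j)|\le-1\qquad\text{for large }j .
\end{equation}
We claim that all data in $\mathcal O_\epsilon$ blow up when $\epsilon$ is small. If not, there is a sequence $\Phi_j$ as above whose solutions $\Psi=\Psi_j$ are global. Fix $R_0>0$. Below, $o(1)$ refers to $j\to\infty$, uniformly for $0\le t\le8R_0$.

\medskip\noindent{\em Step 2: The halo stays dilute.} Choose $\Lambda=\Lambda_j\to\infty$ with $\Lambda K_0(\Xi_j)\to0$. By the H\"older and Sobolev inequalities, $\Xi_j$ has mass $o(1)$ in every ball of radius $3\Lambda$, uniformly in its center.

Let $\chi=\chi_0(\cdot/\Lambda)$, where $0\le\chi_0\le1$, $\chi_0=1$ on $B_2(0)$, $\chi_0=0$ outside $B_3(0)$, and both $\chi_0$ and $(1-\chi_0^2)^{1/2}$ are smooth. Put
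\[
\Theta=\chi\Psi,\qquad\rho'=(1-\chi^2)\rho .
\]
Apply (\ref{eq:flux}) and (\ref{eq:comm}) to $\chi^2$, and to bump functions supported in balls $B_{\Lambda/2}(z)$ with $|z|\ge\Lambda$. For large $j$ these balls miss the support of $\Phi$. We find
\begin{equation}\label{eq:dilute}
\Nn(\Theta)\le n_0+o(1)<n,\qquad\sup_z\int_{B_\Lambda(z)}\rho'=o(1).
\end{equation}
For any $f\ge0$,
\[
D(f)\le C\Big(\sup_z\int_{B_\Lambda(z)}f\Big)^{2/3}\int f^{4/3}+\frac1\Lambda\Big(\int f\Big)^2 .
\]
Indeed, the last term accounts for the pairs with $|x-y|\ge\Lambda/2$. Every other pair lies in a ball $B_\Lambda(z)$ with $z\in\frac\Lambda2\mathbb Z^3$, and we apply (\ref{eq:classical}) on each such ball. Together with Lemma \ref{lem:kin}(i), this gives, uniformly in measurable sets $S$,
\begin{equation}\label{eq:halo}
D(\rho'\one_S)\le o(1)\int_S\ee+o(1).
\end{equation}

\medskip\noindent{\em Step 3: The center.} By (\ref{eq:neg}), $K(\Psi)+1\le\kappa D(\Psi)$. Hence (\ref{eq:halo}) implies $D(\rho')=o(1)D(\Psi)$, and so $D(\Theta)=(1+o(1))D(\Psi)$. With $\tilde\chi=(1-\chi^2)^{1/2}$, we have
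\[
\chi\Omega\chi+\tilde\chi\Omega\tilde\chi=\Omega+\chi[\Omega,\chi]+\tilde\chi[\Omega,\tilde\chi].
\]
Thus $K(\Theta)\le K(\Psi)+o(1)$ by (\ref{eq:comm}). For large $j$, therefore,
\[
K(\Theta)\le\kappa D(\Psi)\le(1+\delta)\kappa_nD(\Theta),\qquad D(\Theta)\ge\frac1{2\kappa}.
\]
So Lemma \ref{lem:slow} applies to $\Theta(t)$. For a test wave $f$, (\ref{eq:flux}) and (\ref{eq:comm}) give
\[
\frac{\dd}{\dd t}\int f\rho_\Theta=\langle\Psi,i[\Omega,\chi f\chi]\Psi\rangle=\langle\Theta,i[\Omega,f]\Theta\rangle+O\big(N\|f\|_{L^\infty}/\Lambda\big).
\]
Hence $\rho_{\Theta(t)}$ satisfies (\ref{eq:transport}) on $[0,8R_0]$ for large $j$. Lemma \ref{lem:center} yields a $\frac18$-Lipschitz curve $X=X_j$.

The ball $B_{5\ell(0)}(X(0))$ has radius at most $10C_\mu\kappa n^2$ and carries mass greater than $(1-\mu)n$. Since $\Xi_j$ has mass $o(1)$ there, this ball meets the support of $\Phi$. So $|X(0)|\le r_0$ for large $j$, with $r_0$ independent of $j$ and $R_0$.

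\medskip\noindent{\em Step 4: Conclusion.} We insert $D(\rho\one_{h>\tau})\le2D(\rho_\Theta\one_{h>\tau})+2D(\rho'\one_{h>\tau})$ into (\ref{eq:W}). By (\ref{eq:layer}), (\ref{eq:halo}) and the choice of $\mu$, for large $j$,
\[
\kappa W\le\frac12\int h\,\ee+\frac LR\quad(0<R\le R_0),\qquad L=\kappa(20C_\mu n^2+N^2+1).
\]
Apply Lemma \ref{lem:crit} with $v_0=\varepsilon=1/8$. Use (\ref{eq:neg}) and $\ee^0_{\Phi_j}\le2\ee^0_\Phi+2\ee^0_{\Xi_j}$, and let $j\to\infty$. The result is
\[
1\le2\int\frac{|x|+r_0}{R_0+|x|+r_0}\,\ee^0_\Phi(x)\,\dd x+\frac{2L+CN}{R_0}.
\]
This is false for large $R_0$, which proves the claim. \done

\subsection{Proof of Theorem \ref{th:radial}}
Take $X=0$, and let $M(r)=\int_{|y|<r}\rho$. Since $\rho\in L^1\cap L^{3/2}$, the integral $\iint\rho(x)\rho(y)|x-y|^{-2}$ is finite. As $b$ is bounded, we may split the integral defining $W$ and apply Newton's theorem:
\[
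W=\int\frac{M(|x|)}{|x|}\,\rho-\int|b|\,\frac{M(|x|)}{|x|^2}\,\rho=\int h\,\frac{M(|x|)}{|x|}\,\rho\le\frac{\Nn^2}R .
\]
Thus (\ref{eq:hyp}) holds with $v_0=0$, $\varepsilon=1/2$ and $L=\kappa\Nn^2$. Since $\En<0$, inequality (\ref{eq:concl}) fails for large $R_0$. For any such $R_0$, Lemma \ref{lem:crit} gives $T\le2R_0$. \done

\appendix

\section{Local Bounds for the Kinetic Energy}

The function $U$ in (\ref{eq:e}) is the usual extension to the half-space; see \cite{CS} for $m=0$. It solves $\partial_s^2U=(-\Delta+m^2)U$, and it minimizes the integral $\int\ee$ among extensions of $\Psi$. Part (i) below is a pointwise form of Daubechies' inequality \cite{Da}, proved in the spirit of Rumin \cite{Ru}. Part (iii) rests on an analogue of the identity in \cite[Lemma 2.1]{BHL}.

\begin{lemma}\label{lem:kin}
Let $\Psi\subset\Hhalf(\RR^3)$ be a finite family.

(i) If $\Psi$ is admissible, then $\rho^{4/3}\lesssim\ee$ almost everywhere.

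(ii) If $v$ is bounded and Lipschitz, and smooth away from $X$ with $|\nabla^2v|\le M/|x-X|$, then $|\langle\Psi,A_v\Psi\rangle|\le\int|v|\,\ee+CM\Nn$.

(iii) If $\Psi\in H^1$, then $2\re\langle\Omega\Psi,iA_b\Psi\rangle\le K-\int h\,\ee+C\Nn/R$.

(iv) If $\widehat\Psi(p)=0$ for $|p|<p_0$ and $f$ is a test wave, then for all $\lambda\in\RR$
\[
K(e^{i\lambda f}\Psi)\le K+\lambda\langle\Psi,i[\Omega,f]\Psi\rangle+\frac{\lambda^2\Nn}{2p_0}.
\]
\end{lemma}

\pf (i) The convolution kernel of $e^{-s\Omega}$ has squared $L^2$-norm at most $(2\pi)^{-3}\int e^{-2s|p|}\,\dd p=Cs^{-3}$. Admissibility gives $|U(x,s)|^2\le Cs^{-3}$. For almost every $x$ and all $s>0$, therefore,
\[
|\Psi(x)|\le|U(x,s)|+\int_0^s|\partial_sU|\le Cs^{-3/2}+s^{1/2}\ee(x)^{1/2}.
\]
Optimizing in $s$ yields $|\Psi|\lesssim\ee^{3/8}$.

For (ii) and (iii) we may assume that $X=0$ and, by density, that $\widehat\Psi\in C_c^\infty(\RR^3\setminus\{0\})$. Then $U$ is a Schwartz function of $x$ that decays exponentially in $s$. For the rest of this proof, $\iint$ denotes integration over $\RR^3\times(0,\infty)$. Plancherel's theorem and Kato's inequality give
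\begin{equation}\label{eq:errors}
\iint s|\nabla U|^2\le\iint s|\partial_sU|^2=\frac\Nn4,\qquad\iint\frac{|U|^2}{|x|}\le\frac{\pi}4\Nn .
\end{equation}

(ii) Put $j=\im(\overline U\nabla U)$ and $j_0=\im(\overline U\partial_sU)$, summed over the components. Then
\[
\partial_sj=2\im(\partial_s\overline U\,\nabla U)+\nabla j_0,\qquad\partial_sj_0=-\dv j .
\]
Since $\langle\Psi,A_v\Psi\rangle=-\iint v\cdot\partial_sj$, integration by parts in $x$ and $s$ gives
\begin{align*}
\langle\Psi,A_v\Psi\rangle&=-2\iint v\cdot\im(\partial_s\overline U\,\nabla U)+\iint(\dv v)\,j_0\\
&=-2\iint v\cdot\im(\partial_s\overline U\,\nabla U)-\iint s\,(\nabla\dv v)\cdot j .
\end{align*}
The first term is at most $\int|v|\,\ee$ in modulus. By Hardy's inequality and (\ref{eq:errors}), the second is at most $CM\iint s|\nabla U|^2\le CM\Nn$.

(iii) The operator $iA_b$ is antisymmetric. Differentiating $\re\langle\Omega U,iA_bU\rangle$ in $s$, and then integrating by parts in $x$, we obtain
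\begin{align*}
2\re\langle\Omega\Psi,iA_b\Psi\rangle&=\int_0^\infty2\re\langle-\Delta U,iA_bU\rangle\,\dd s\\
&=\iint\Big(2\sum_{k,l}\partial_kb_l\,\re(\partial_k\overline U\,\partial_lU)-\frac12(\Delta\dv b)|U|^2\Big).
\end{align*}
There is no contribution from $x=0$, because $\nabla^2b$ is bounded. We now use (\ref{eq:b1}), (\ref{eq:b2}), (\ref{eq:errors}) and the identity $K=2\iint(|\nabla U|^2+m^2|U|^2)$. They show that the right side is at most
\[
K-2\iint h\,(|\nabla U|^2+m^2|U|^2)+\frac{C\Nn}R=K-\int h\,\ee+\iint hQ+\frac{C\Nn}R,
\]
where $Q=|\partial_sU|^2-|\nabla U|^2-m^2|U|^2$. The equation for $U$ gives $\partial_sQ=-2\dv\re(\partial_s\overline U\,\nabla U)$. Hence, by (\ref{eq:errors}),
\[
\iint hQ=-\iint s\,h\,\partial_sQ=-2\iint s\,\nabla h\cdot\re(\partial_s\overline U\,\nabla U)\le\frac\Nn{2R}.
\]

(iv) Use $e^{i\lambda f}U$ as a trial extension of $e^{i\lambda f}\Psi$. This gives
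\[
K(e^{i\lambda f}\Psi)\le K+2\lambda\iint\nabla f\cdot j+\lambda^2\iint|U|^2 .
\]
Both sides are differentiable in $\lambda$ and agree at $\lambda=0$. So the coefficient of $\lambda$ equals $\langle\Psi,i[\Omega,f]\Psi\rangle$. Finally, $\iint|U|^2=\frac12\langle\Psi,\Omega^{-1}\Psi\rangle\le\Nn/(2p_0)$. \done

\section{Bounds for the Critical Coupling Constant}

Variational problems related to (\ref{eq:kn}) are studied in \cite{LY,LL10,WZZ}. We need a strict monotonicity estimate that is uniform in $n$, and we prove it here. First, (\ref{eq:classical}) and Lemma \ref{lem:kin}(i) with $m=0$ give, for a universal $c_0>0$,
\begin{equation}\label{eq:lower}
\kappa_n\ge\max\Big\{c_0n^{-2/3},\frac4{\pi n}\Big\}.
\end{equation}

\begin{lemma}\label{lem:conc}
Let $\Psi\ne0$ be admissible, with $\Nn\le n$ and $K_0\le\nu D$. If $\kappa_{n'}\ge(1+g)\nu$ with $0<g\le1$, then some ball of radius $C_gn^2/D$ carries mass greater than $n'$.
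\end{lemma}

\pf Choose $0\ne\zeta\in C_c^\infty(B_1(0))$ with $0\le\zeta\le1$ and $\int\zeta^2\le(1+g/2)\int\zeta^4$. Put $\zeta_z=\zeta((\cdot-z)/\ell)$. Suppose that every ball of radius $\ell$ carries mass at most $n'$. Then $K_0(\zeta_z\Psi)\ge(1+g)\nu D(\zeta_z\Psi)$ for all $z$. We integrate this over $z$, using
\[
\int K_0(\zeta_z\Psi)\,\dd z=\iint|p+q|\,|\widehat{\zeta_0}(q)|^2|\widehat\Psi(p)|^2\,\dd p\,\dd q\le\ell^3\Big(\int\zeta^2\Big)\Big(K_0+\frac{C_gn}\ell\Big)
\]
and
\[
\int\zeta_z(x)^2\zeta_z(y)^2\,\dd z\ge\ell^3\Big(\int\zeta^4-C_g\frac{|x-y|}\ell\Big).
\]
It follows that
\[
\frac{1+g}{1+g/2}\,\nu D\le K_0+\frac{C_g(n+\nu n^2)}\ell .
\]
Now $K_0\le\nu D$, and $\nu n\ge1$ by (\ref{eq:lower}). Hence $gD/3\le2C_gn^2/\ell$. This fails if $\ell$ is a large enough multiple of $n^2/D$. \done

\begin{lemma}\label{lem:count}
For every $M\ge1$ there is $\beta_M>0$ with the following property. For each $Z\ge3/\pi$, there is a subspace of $\Hhalf$ of dimension at least $MZ^3$ on which
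\[
\sqrt{-\Delta}-\frac Z{1+|x|}\le-\beta_MZ
\]
as a quadratic form.
\end{lemma}

\pf On the cube $(2^j,2^{j+1})^3$, with $j\ge0$, we have $1+|x|\le5\cdot2^j$. Let $S_j$ be the span of its Dirichlet eigenfunctions with eigenvalue at most $(2^{-j}Z/20)^2$, extended by zero. Then $\dim S_j\ge cZ^3$ for $Z\ge Z_0$, with universal $c$ and $Z_0$. For $u_j\in S_j$,
\[
K_0(u_j)\le\|u_j\|_{L^2}\|\nabla u_j\|_{L^2}\le\frac{2^{-j}Z}{20}\|u_j\|_{L^2}^2 .
\]
Recall that $K_0(u)$ is a constant multiple of $\iint|u(x)-u(y)|^2|x-y|^{-4}$. For given $x$ and $y$, at most two of the differences $u_j(x)-u_j(y)$ are nonzero. Hence $K_0(\sum u_j)\le2\sum K_0(u_j)$. On $S_0\oplus\dots\oplus S_{I-1}$ the form is therefore at most $-2^{-I}Z/10$. Taking $I\ge M/c$ settles the case $Z\ge Z_0$.

For $3/\pi\le Z\le Z_0$, the form decreases with $Z$. So it suffices to find negative definite subspaces of arbitrarily large dimension when $Z=3/\pi$. Since Kato's constant is sharp, there is $u\in C_c^\infty(\RR^3\setminus\{0\})$ with $K_0(u)=1<Z\int|u|^2/|x|$. Put $u_j=\lambda^{-j}u(\cdot/\lambda^j)$ for $1\le j\le I$. As $\lambda\to\infty$, these functions acquire disjoint supports and become asymptotically orthonormal in $\dot H^{1/2}$. The matrix of the form then converges to $1-Z\int|u|^2/|x|<0$ times the identity. \done

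\begin{lemma}\label{lem:binding}
(a) We have $\kappa_n\le\kappa_{n'}\le(n/n')\kappa_n$ for $n'\le n$. Moreover, $\kappa_n=\kappa_1/n$ for $n\le1$, and $\kappa_n\lesssim n^{-2/3}$ for $n\ge1$.

(b) There is a universal $c_1\in(0,1]$ such that $\kappa_{(1-\mu)n}\ge(1+c_1\mu)\kappa_n$ for all $n>0$ and $0\le\mu\le1/2$.

(c) The infimum (\ref{eq:kn}) is unchanged if we allow only real-valued families in $C_c^\infty$ with at most $\lceil n\rceil$ components.
\end{lemma}

\pf (a) The first two statements follow by multiplying $\Psi$ by a constant, since every family with $\Nn\le1$ is admissible. For the last, take the lowest $\lfloor n\rfloor$ Dirichlet eigenfunctions of the unit cube. They have $K_0\lesssim n^{4/3}$ and $n^2\lesssim D$.

(b) By (a), we may assume $n\ge1$. Let $\Psi$ be admissible, with $\Nn\le(1-\mu)n$ and $\nu:=K_0/D\le2\kappa_{(1-\mu)n}$. Then $\nu\lesssim n^{-2/3}$. Put
\[
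n'=\max\Big\{\Big(\frac{3c_0}{4\nu}\Big)^{3/2},\frac3{\pi\nu}\Big\},\qquad Z=\nu n' .
\]
Then $Z\ge\max\{3/\pi,cn^{1/3}\}$, and $\kappa_{n'}\ge\frac43\nu$ by (\ref{eq:lower}). By Lemma \ref{lem:conc}, after a translation, the ball $B_\ell(0)$ carries mass greater than $n'$, where $\ell=Cn^2/D\lesssim n^{4/3}/K_0$. Consequently,
\[
V:=\frac\nu{|x|}*\rho\ge\frac Z{\ell+|x|},\qquad\frac Z\ell\ge\frac{cK_0}n .
\]
Since $V\in L^4\cap L^\infty$, the operator $\mathsf H=\sqrt{-\Delta}-V$ has essential spectrum $[0,\infty)$. Apply Lemma \ref{lem:count}, rescaled by $\ell$, with a universal $M$ such that $MZ^3\ge2n$. By the min-max principle, the lowest eigenvalues of $\mathsf H$ satisfy
\[
E_1\le\dots\le E_{\lceil n\rceil}\le-c_1K_0/n
\]
for a universal $c_1\in(0,1]$. Let $S(t)=\int_0^tE_{\lceil\tau\rceil}\,\dd\tau$ for $0\le t\le n$. This is the minimum of $\operatorname{tr}(\mathsf H\gamma)$ over $0\le\gamma\le1$ with $\operatorname{tr}\gamma\le t$. In particular,
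\[
S((1-\mu)n)\le\langle\Psi,\mathsf H\Psi\rangle=K_0-2\nu D=-K_0 .
\]
Let $\Psi'$ consist of the first $\lceil n\rceil$ orthonormal eigenfunctions, chosen real, with the last one scaled so that $\Nn(\Psi')=n$. Then $\Psi'$ is admissible, and
\[
\langle\Psi',\mathsf H\Psi'\rangle=S(n)\le S((1-\mu)n)-c_1\mu K_0\le-(1+c_1\mu)\nu D .
\]
By the Cauchy-Schwarz inequality for $D$, it follows that
\[
K_0(\Psi')+(1+c_1\mu)\nu D\le\int V\rho_{\Psi'}\le2\nu\sqrt{D\,D(\Psi')} .
\]
The arithmetic-geometric mean inequality now gives
\[
\kappa_n\le\frac{K_0(\Psi')}{D(\Psi')}\le\frac\nu{1+c_1\mu}.
\]
Letting $\nu$ approach $\kappa_{(1-\mu)n}$ proves (b).

(c) Again we may assume $n\ge1$. The construction in (b), with $\mu=0$, produces real-valued almost optimal families with $\lceil n\rceil$ components. Approximate them in $\Hhalf$ by real functions in $C_c^\infty$, and multiply by a factor slightly less than one to restore the constraints. \done

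\end{document}
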